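\documentclass[11pt,a4paper]{llncs}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\plog}{\operatorname{polylog}}
\newcommand{\occ}{\mathit{occ}}
\newcommand{\sep}{\texttt{\#}}

\begin{document}
\title{Self-Indexing Dynamic Collections within the Size of LZ77}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We present a self-index for a collection of documents under insertions and
deletions, whose size follows that of the LZ77 parse of the collection as it
changes. If the current collection has $z$ phrases and $N$ bounds its length,
the index takes $O(z+\plog N)$ words, including all the memory used by the
updates. It inserts or deletes a document in amortized polylogarithmic time per
symbol. It finds the $\occ$ occurrences of a pattern of length $m$ in
$O((m+\occ)\log^3N)$ time, however deeply the parse is nested. The main tool
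is an algorithm that receives a parse with $s$ phrases, discards any set of
documents, and reparses and indexes the rest in $s\plog N$ time. It never
decompresses the text, and its space is linear in its input and output.
\end{abstract}

\section{Introduction and Related Work}

A self-index stores a text in compressed form and searches it without
decompressing it. On collections of near-identical documents, such as genomes
or the versions of a program, the usual yardstick for its size is the number
$z$ of phrases of the LZ77 parse \cite{ZL77}. These collections also change
constantly, as new documents arrive and old ones expire or are withdrawn.

Kreft and Navarro \cite{KN11}, building on K\"arkk\"ainen and Ukkonen
\cite{KU96}, gave the first self-index of $O(z)$ words. It is static, and a
search takes $O(m^2h)$ time plus the cost of reporting, where the nesting depth
$h$ of the parse can be as large as $z$. They closed with three questions: how
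to build the index in compressed space, how to make it dynamic, and how to
restrict a search to a range of documents.

Later indexes obtained good worst-case search times by using more space; see
the survey \cite{Nav21}. They take $O(z\log(n/z))$ words on a text of length
$n$ \cite{BEGV18}, or the size of a grammar \cite{CEKNP21}, or
$O(\delta\log(n/\delta))$ words for substring complexity $\delta$
\cite{KNO24}. The extra space pays for random access, which is not known to be
possible in $n^{o(1)}$ time within $O(z)$ words \cite{DK26}. The LZ-End parse
does allow fast access in linear space \cite{KS22,BG26}, but both LZ-End parses
and grammars can be $\Theta(\log n)$ times larger than $z$ \cite{Sep26}.

Work on construction and updates has the same overhead. Dynamic self-indexes
for document collections were first built for statistical compression
\cite{CHLS07,MNV15}. For repetitive texts, Nishimoto et al.\ \cite{NIIBT20}
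maintain a grammar of $O(z\log n\log^*n)$ words. Kosolobov \cite{Kos26} builds
an index in one pass within $O(\delta\log(n/\delta))$ words. Text can be added
to the $r$-index \cite{GNP20,BGI20}, whose size, the number of runs in the
Burrows-Wheeler transform, is incomparable with $z$. Algorithms that start from
an LZ77 parse and run in compressed time expand it into a grammar \cite{KK23},
and the linear-space conversions of \cite{GGJN24} start from a grammar.

In this paper we remove the overhead. Our index takes $O(z+\plog N)$ words at
all times, where $z$ refers to the \emph{current} collection and $N$ bounds its
length. Documents are inserted and deleted in amortized $\plog N$ time per
symbol, and a search takes $O((m+\occ)\log^3N)$ time. A batch of $k$ arbitrary
copy-and-paste operations takes $(z+k)\plog N$ time, regardless of the lengths
involved. This answers the first two questions of Kreft and Navarro.
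Section~\ref{sec:concl} shows that the third is as hard as set disjointness.

Deletions are the main difficulty. A deleted document may be the source of much
of the remaining text. Keeping it wastes space, and rereading its dependents
takes far too long. We therefore reparse the collection periodically, in time
nearly proportional to its compressed size. Such a computation would normally
build a grammar, which we have no room to store. We instead regenerate one level
of the grammar at a time, directly from the parse. The same grammar tells us
where to place the phrase boundaries so that searching needs only sequential
access to the text.

We borrow several ideas. Positions are moved in bulk through the parse as in
the winding of Farach and Thorup \cite{FT98}, used for batched extraction by
Bille et al.\ \cite{BEGGP20}. The grammar is Je\.z's recompression
\cite{Jez15}, and Lemma~\ref{lem:offsets} extends the observation that such
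grammars need few pattern cuts \cite{CEKNP21}. Phrases are merged as by Fischer
et al.\ \cite{FGGK15}. The functions $\phi$ and $\Psi$ are modeled on those of
the $r$-index \cite{GNP20}. Updates are buffered in an uncompressed index, as
in \cite{MNV15}.

Our algorithms are randomized and correct with high probability. We do not
support fast access to, or editing of, a single arbitrary position. We have not
optimized the polylogarithmic factors or implemented the index.

\section{Access to LZ-Compressed Texts}

A collection of nonempty documents $D_1,\dots,D_d$, in order of insertion, is
the text $T=D_1\sep\cdots D_d\sep$. Neither documents nor patterns contain
$\sep$. A text of length $n$ has \emph{positions} $1,\dots,n$ and
\emph{boundaries} $0,\dots,n$. We write $T(x,y]$ for $T_{x+1}\cdots T_y$, and
say that boundary $b$ is \emph{inside} $(x,y]$ if $x<b<y$.

\begin{definition}
A \emph{parse} cuts $T$ into \emph{phrases}. A phrase is either one symbol (a
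\emph{literal}) or a \emph{copy}: a string of length at least $2$, without
$\sep$, with a designated occurrence that starts earlier (its \emph{source}).
The parse is \emph{non-overlapping} if every source ends before its copy
begins. The least size of a non-overlapping parse is $z(T)$.
\end{definition}

Greedy parsing attains $z(T)$. It is within a factor of $2$ of the size of the
LZ77 parse used in \cite{KN11}, if the separators are taken to be distinct.

We use a RAM with words of $\Theta(\log N)$ bits, where $N$ bounds the text
length and the number of operations. Symbols are positive integers of value
$N^{O(1)}$. The notation $\Ot$ hides $\plog N$ factors. We call a task of size
$s$ \emph{lean} if it takes $\Ot(s)$ time and $O(s+\plog N)$ words. A sequence
of $\plog N$ lean tasks that pass $O(s)$ words to one another is lean.

\subsection{Batched Access}

Consider \emph{tokens} placed at integer positions of absolute value $O(N)$.
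Tokens at equal positions are ordered by fixed distinct priorities. A
\emph{move} takes all the tokens from some position onward and translates them
by an integer. The sorted sequence then consists of maximal \emph{runs} of
moved and of unmoved tokens. The next bound is essentially from \cite{FT98}.

\begin{lemma}\label{lem:tokens}
If $K\le N^{O(1)}$ tokens are inserted and $J$ moves are made, the moves
produce $O((K+J)\log N)$ runs in total.
\end{lemma}
\begin{proof}
Give a token the coordinate $K\cdot\text{position}+\text{priority}$, with
priorities in $[1,K]$. Coordinates are distinct integers in a range of size
$V=N^{O(1)}$. Let $\Phi\ge0$ be the sum of the logarithms of the gaps between
consecutive coordinates. An insertion raises $\Phi$ by at most $\log V$.

Suppose a move produces $t$ runs, separated by gaps $g_1,\dots,g_{t-1}$. Gaps
within runs do not change. For $i\le t-2$, runs $i$ and $i+2$ were consecutive
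before the move, with a gap of at least $g_i+g_{i+1}$. Since
$\log(g_i+g_{i+1})\ge1+\frac12(\log g_i+\log g_{i+1})$, the move lowers $\Phi$
by at least $t-2-\log V$. \qed
\end{proof}

We keep the tokens in balanced trees with split and join, with subtree sums and
lazily propagated updates. A move then costs $O(\log N)$ time per run, and can
apply a common update to the values carried by the tokens of each run.

Fix a prime $q=N^{\Theta(1)}$ with a large enough exponent. A
\emph{description} of a sequence $w[1,n]$ over $\mathbb{F}_q$ cuts it into
pieces. Each piece is one explicit entry, a stretch of zeros, or a copy of an
interval that ends before the piece begins.

\begin{lemma}\label{lem:sums}
Given a description with $s$ pieces and $r\in\mathbb{F}_q^*$, computing
$F(x)=\sum_{y\le x}w[y]\,r^y$ at $O(s)$ given positions is lean.
\end{lemma}
\begin{proof}
Let piece $j$ be $(e_{j-1},e_j]$, and let $F(x)=0$ for $x\le0$. All $x$ in
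piece $j$ satisfy
\[
 F(x)=\alpha_jF(x-d_j)+c_j\qquad\text{and}\qquad x-d_j\le e_{j-1}.
\]
For a copy at distance $d_j$, take $\alpha_j=r^{d_j}$ and
$c_j=F(e_{j-1})-\alpha_jF(e_{j-1}-d_j)$. For the other pieces, take $d_j=n$,
$\alpha_j=0$ and $c_j=F(e_{j-1})+w[e_j]r^{e_j}$. Only $c_j$ is unknown. It
follows from $F$ at no more than two positions $\le e_{j-1}$, the
\emph{probes} of piece $j$.

To \emph{push} $x\le e_b$ through the pieces $[a,b]$, for $j=b,\dots,a$
subtract $d_j$ from $x$ if $x>e_{j-1}$. Call the result $x^{a}$. Pushing a set
of tokens takes $b-a+1$ moves. If $c_a,\dots,c_b$ are known, each token can
also accumulate the affine map that gives $F(x)$ from $F(x^a)$.

The procedure $\textsc{Solve}(a,b)$ receives $F(x^a)$ for each probe $x$ of the
pieces $[a,b]$, and computes $c_a,\dots,c_b$. If $a=b$ then $x^a=x$ and we are
done. Otherwise let $h=\lfloor(a+b)/2\rfloor$ and call $\textsc{Solve}(a,h)$.
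Push each probe $x$ of the pieces $[h+1,b]$ through $[h+1,b]$ to obtain
$x^{h+1}$. Push it on through $[a,h]$, whose constants are now known, to obtain
$F(x^{h+1})$ from $F(x^a)$. Then call $\textsc{Solve}(h+1,b)$.

We start with $\textsc{Solve}(1,s)$, where $F(x^1)=0$, and finally push the
queries through $[1,s]$. By Lemma~\ref{lem:tokens}, each depth of the recursion
takes $\Ot(s)$ time. The space of the active calls decreases geometrically.
\qed
\end{proof}

A non-overlapping parse is a description of its text. With $r=1$,
Lemma~\ref{lem:sums} yields symbols. With a random $r$, it yields Karp--Rabin
fingerprints \cite{KR87}. With high probability these distinguish all
different substrings of equal length, and we assume so from now on. Binary
search then gives longest common extensions, in either direction, for $O(s)$
pairs of positions. Hence it is lean to compare $O(s)$ pairs of substrings or
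of reversed substrings. It is also lean to sort $O(s)$ of them, with a sorting
network of depth $O(\log^2s)$.

\subsection{Sequential Access}

Searches cannot wait for a batch. They will only need, however, to read outward
from a few marked positions.

\begin{lemma}\label{lem:seq}
Given a non-overlapping parse of $T$ with $s$ phrases and $O(s)$ marked
positions, there is a structure of $O(s)$ words that reads $T$ leftward or
rightward from any marked position in $O(\log N)$ time per symbol. Building it
is lean.
\end{lemma}
\begin{proof}
We arrange the positions in a circular list that initially holds only a
sentinel $0$. The phrases are processed left to right. Each position of a copy
is inserted right after its source position. A literal is inserted right after
$0$, so we treat $[0,0]$ as its source. For example, take the parse
$\texttt{a|b|ab|aba|}\sep$ with both sources starting at $1$. Its list is
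$0,8,2,6,4,1,5,3,7$.

Let $\phi(x)$ be the successor of $x$ in the list, and $\pi(x)$ its rank, with
$\pi(0)=0$. By induction, every position holds the symbol of the nearest
literal at or before it in the list. The ranks of the literals thus let us
obtain $T_x$ from $\pi(x)$ by a predecessor search. It remains to store the
permutation $\Psi(\pi(x))=\pi(x+1)$, where positions and ranks are taken modulo
$n+1$.

\paragraph{Few breaks.}
Call $x$ a \emph{break} if $\phi(x+1)\ne\phi(x)+1$. When we insert a phrase
$[a,b]$ with source $[a-d,b-d]$, the new $\phi$ on the phrase is the old $\phi$
on the source, and on the source it becomes $y\mapsto y+d$. The breaks in
$[a-d,b-d)$ are therefore translated by $d$. New breaks can arise only at
$a-d-1$, $b-d$ and $a-1$. Tracking these candidates in a balanced tree, and
adding $n$, gives a set $X$ of at most $3s+1$ positions that contains all the
breaks. For $x\notin X$,
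\[
 \Psi(\pi(x)+1)=\pi(\phi(x)+1)=\pi(\phi(x+1))=\Psi(\pi(x))+1 .
\]
Hence $\Psi$ translates each of the arcs into which $\pi(X)$ cuts the circle of
ranks. The pairs $(\pi(x),\pi(x+1))$ for $x\in X$ give both $\Psi$ and
$\Psi^{-1}$ by a successor search. We also store the ranks of the marked
positions.

\paragraph{Computing ranks.}
We need $\pi$ at $O(s)$ positions, and we place a \emph{query token} on each.
We remove the phrases right to left. When $[0,b]$ remains, let $\omega(y)$ be
the distance in the final list from $y$ to the next remaining position.
Initially $\omega=1$. If $[a,b]$ is the last phrase, each $x\in[a,b]$ is the
next remaining position after $x-d$. So
\[
 \pi(x)=\pi(x-d)+\omega(x-d),
\]
and removing the phrase adds $\omega(x)$ to $\omega(x-d)$.

We represent $\omega(y)$ as the sum of the \emph{weight tokens} at positions
$\le y$, starting with one token of weight $1$ at position $0$. Weight tokens
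precede query tokens at equal positions, and lie at positions $\le b+1$. To
remove $[a,b]$, insert at $a$ a token of weight $\omega(a-1)$. Insert at $b+1$
a token that makes the weights from $a$ onward sum to zero. By themselves, the
tokens from $a$ onward now represent $\omega$ on $[a,b]$ and zero elsewhere.
Moving them by $-d$ therefore updates $\omega$ correctly.

The query tokens in $[a,b]$ move with them. Each adds to its accumulator the
old value $\omega(x-d)$, which is the sum of the unmoved weights that precede
it. This sum is constant on a run. In the end all query tokens are at $0$ and
hold their ranks. There are $O(s)$ tokens and $s$ moves, so
Lemma~\ref{lem:tokens} applies. \qed
\end{proof}

\section{Reparsing in Compressed Space}

In this section a collection $U$ is given by a non-overlapping parse with $s$
phrases, and each of its documents is marked \emph{live} or \emph{dead}. Let
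$T$ be the collection of the live documents and $z=z(T)$. A sorted table of the
documents translates positions between $T$ and $U$. The word \emph{leftmost}
always refers to live documents only. Batches larger than $s$ are served $s$
items at a time.

\subsection{Regenerating a Grammar Level by Level}

Recompression \cite{Jez15} defines sets $B_0\supseteq B_1\supseteq\cdots$ of
boundaries of $U$. The intervals between consecutive elements of $B_k$ are the
\emph{nodes of level $k$}, and each has a \emph{label}. The nodes of level $0$
are the symbols. A boundary is \emph{removable} if it is not an end of $U$ and
is not adjacent to a $\sep$. Round $k$ obtains $B_{k+1}$ from $B_k$ by looking
at the labels $A,A'$ on the left and right of each removable boundary.
\begin{itemize}
\item If $k$ is even, the boundary is removed when $A=A'$.
\item If $k$ is odd, it is removed when $h_k(A)=0$ and $h_k(A')=1$. Here $h_k$
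is a pairwise independent hash function onto $\{0,1\}$, stored in $O(1)$ words.
\end{itemize}
The symbol $\sep$ keeps its label. Other nodes of level $k+1$ receive positive
integer labels, which are equal exactly when the label sequences of their
children are equal. Thus a node is a run of equal children or has at most two
children. In an odd round we have $A\ne A'$, so each removable boundary is
removed with probability $1/4$. We stop at a level $H$ where every document is
one node.

\begin{definition}
The \emph{cores} of an interval $I$ are $K_0=I,K_1,K_2,\dots$. If at least two
boundaries of $B_{k+1}$ are inside $K_k$, then $K_{k+1}$ extends from the first
of them to the last. Otherwise $K_{k+1}$ is empty.
\end{definition}

The fate of a boundary depends only on the two adjacent labels. Induction on
$k$ therefore gives \emph{local consistency}. In any two occurrences of a
string, $K_k$ lies at the same offsets and consists of the same labeled nodes
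of level $k$. The boundaries of $B_{k+1}$ inside $K_k$ also lie at the same
offsets.

\begin{lemma}\label{lem:levels}
There is a lean randomized choice of the functions $h_k$ such that
$H=O(\log N)$, each level has $O(s)$ distinct labels, and the following task is
lean: given $k$ and $O(s)$ positions, find the nodes of level $k$ that cover
them, with their labels.
\end{lemma}
\begin{proof}
A node of level $k$ is \emph{exposed} if it is not in the core $K_k$ of a copy
of the given parse. Let $M_k$ be the number of exposed nodes, so $M_0\le s$. A
node that is not exposed repeats an earlier node, by local consistency. Hence
every label appears on an exposed node. The \emph{state} of level $k$ consists
of the exposed nodes, their labels, and the cores of the copies.

Consider the sequence that holds the label of each node of level $k$ at its
last position, and zeros elsewhere. The state describes it with $O(M_k+s)$
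pieces, since each core is a copy. Lemma~\ref{lem:sums} with $r=1$ and binary
search then find the nodes that cover given positions, with their labels.

\paragraph{One round.}
Call a positive boundary of $B_k$ \emph{outer} if it is not inside the core
$K_k$ of a copy. There are at most $M_k+s$ of these. We find the labels on both
sides of each, and so decide whether it survives. Inside a core, $B_{k+1}$ is
copied from the source. Thus the indicator sequence of $B_{k+1}$ has a
description with $O(M_k+s)$ pieces. Lemma~\ref{lem:sums} then gives $|B_{k+1}|$
and batched predecessor and successor searches in $B_{k+1}$. These yield the
new cores and the new exposed nodes.

The children of a node are determined by its length and the labels of its first
and last child. We find these triples and assign the labels by sorting them.

\paragraph{Size.}
The right end of a new exposed node is either a surviving outer boundary or the
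first boundary of $B_{k+1}$ inside some old core. Hence $M_{k+1}\le M_k+2s$.

For any fixed set of removable boundaries, an odd round removes at least $1/8$
of them with probability at least $1/7$, by Markov's inequality. We redraw
$h_k$ until this happens. The set is that of the removable outer boundaries if
$k\equiv1\pmod4$, and that of all removable boundaries if $k\equiv3\pmod4$.
Both conditions can be checked, and $O(\log N)$ trials suffice with high
probability.

The second condition gives $H=O(\log N)$. At most $s$ positive boundaries are
not removable, so the first gives $M_{k+1}\le\frac78M_k+2s$ in every fourth
round. Hence $M_k=O(s)$ for all $k$.

We retain only the functions $h_k$. They determine the rest of the computation,
so we reach any level by running the rounds again. \qed
\end{proof}

\subsection{Anchors}

\begin{definition}
A node within a live document is \emph{first} if it is the leftmost node of its
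level with its label. If a first node of level $k+1$ has at least two children,
the right end of its first child is an \emph{anchor of level $k$}.
\end{definition}

There are $O(s)$ anchors per level, and listing those of one level is lean.
Indeed, the first nodes of level $H$ are among the live documents. A first node
of level $k$ is the first or last child of a first node of level $k+1$. So we
descend from level $H$ with Lemma~\ref{lem:levels}, keeping the leftmost
candidate for each label.

The next lemma serves both the construction and the searches.

\begin{lemma}\label{lem:offsets}
Let $Y$, with $|Y|\ge2$, occur in a live document. There is a set $C(Y)$ of at
most $4H$ offsets in $Y$ such that:
\begin{enumerate}
\item[(i)] the leftmost occurrence of $Y$ has an anchor inside it at an offset
in $C(Y)$;
\item[(ii)] in every other live occurrence, all the anchors inside it are at
offsets in $C(Y)$.
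\end{enumerate}
\end{lemma}
\begin{proof}
For each $k<H$ with $K_k$ nonempty, put in $C(Y)$ the offsets of the following
boundaries, when they exist and are inside the occurrence:
\begin{enumerate}
\item[(a)] the first boundary of $B_{k+1}$ inside $K_k$;
\item[(b)] the last boundary of $B_{k+1}$ inside $K_k$;
\item[(c)] the end of the first node of $K_k$;
\item[(d)] the end of the node of level $k$ that starts at the boundary (b).
\end{enumerate}
By local consistency, these offsets do not depend on the occurrence.

Let $p$ be the anchor of a first node $v$ of level $k+1$, and let $p$ be inside
a live occurrence $I$ of $Y$. We claim that the offset of $p$ is in $C(Y)$ or
$v\subseteq K_{k+1}$.

Suppose $p$ is not inside $K_k$. Take $j<k$ such that $p$ is inside $K_j$ but
not inside $K_{j+1}$. Since $p\in B_k\subseteq B_{j+1}$, it is of type (a) or
(b) for $j$.

Suppose now that $p$ is inside $K_k$. Then the first child of $v$ is a node of
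$K_k$. If it is the first one, $p$ is of type (c). Otherwise $v$ starts at a
boundary of $B_{k+1}$ inside $K_k$. If this is the last such boundary, $p$ is
of type (d). If it is not, then $v\subseteq K_{k+1}$. This proves the claim.

If $v\subseteq K_{k+1}$, every occurrence of $Y$ has a node with the label of
$v$ at the same offset. As $v$ is first, $I$ is leftmost. This proves (ii).

For (i), let $I$ be leftmost and let $v$ be the lowest node containing it. Then
$v$ is first, and $I$ meets at least two of its children. One of them is the
first child: otherwise $v$ is a run, and $I$ could be shifted left by the
length of a child. So the anchor of $v$ is inside $I$. Since $v$ contains $I$,
it does not lie in $K_{k+1}$, and the claim applies. \qed
\end{proof}

\subsection{Choosing the Phrases}

We will use a \emph{grid} of $t$ points, one per row and column, each of which
can be activated or deactivated. We store a wavelet tree \cite{GGV03} with one
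additional bit per point and level, and a tree of partial sums over the words
that hold these bits. This takes $O(t)$ words and is built level by level in
the same space. It changes the status of a point, or counts the active points
in a rectangle, in $O(\log^2N)$ time. Bisecting the columns reports the active
points of a rectangle in $O(\log^3N)$ time each.

\begin{lemma}\label{lem:leftmost}
Given $O(s)$ intervals of length at least $2$ within live documents, finding
the leftmost occurrences of their strings is lean.
\end{lemma}
\begin{proof}
Fix one of the $4H$ ways in which an offset enters $C(Y)$, and fix a level of
anchors. Compute that offset for each query by following its cores with
Lemma~\ref{lem:levels}. The offset splits the query string as $Y=Y'Y''$.

Sort the anchors by the reversed text that precedes them, and also by the text
that follows them. The two orders define a grid. The anchors preceded by $Y'$
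and followed by $Y''$ form a rectangle, which we find by binary search for all
the queries together.

We find the leftmost anchor in each rectangle by another simultaneous binary
search. Each of its $O(\log N)$ passes activates the anchors from left to
right, and tests each rectangle for emptiness at its current threshold.

Every anchor found gives a live occurrence of $Y$. By
Lemma~\ref{lem:offsets}(i), one of the $O(H^2)$ choices gives the leftmost.
\qed
\end{proof}

\begin{lemma}\label{lem:parses}
In $\Ot(s)$ time and $O(s+z+\plog N)$ words we can compute two parses of $T$,
each with at most $2z$ phrases. The \emph{search parse} has only anchors as
boundaries inside documents. The \emph{extraction parse} is non-overlapping.
\end{lemma}
\begin{proof}
For the search parse, call an interval \emph{good} if it has no $\sep$ and its
string has a live occurrence that starts earlier. Subintervals of good
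intervals are good. Lemma~\ref{lem:leftmost} tests goodness and supplies
sources.

Start from the $O(sH)$ boundaries that are anchors or are adjacent to a $\sep$.
They define a parse, because by Lemma~\ref{lem:offsets}(i) a longer-than-one
interval of a document with no anchor inside is good. We process these
boundaries left to right, $s$ at a time. Each group, together with the boundary
that follows it, is obtained by scanning all levels and keeping the smallest
boundaries not yet processed.

Within a group, select every other undecided boundary, and test the union of
its two adjacent phrases. These unions are disjoint. If a union is good, remove
the boundary; otherwise fix it permanently. After $O(\log N)$ rounds the group
is decided.

Phrases only grow, so in the end no two adjacent phrases have a good union.
Each such union therefore has a boundary of an optimal non-overlapping parse
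inside it. Pairing the phrases consecutively shows that there are at most $2z$.
Besides the current group we store only fixed boundaries, which gives the space
bound.

For the extraction parse, call an interval good if it has no $\sep$ and its
leftmost occurrence ends before it begins. This property is also inherited by
subintervals. Cut each copy of the search parse, at distance $d$ from its
source, after $d,3d,7d,\dots$ symbols. By periodicity, the resulting pieces are
good, and there are $O(sH\log N)$ of them. Merge them as before. This also
shows that $z=\Ot(s)$. \qed
\end{proof}

\section{Pattern Searches}

We apply Lemma~\ref{lem:seq} to the extraction parse. We mark the first
position of every document and the last position of every phrase of the search
parse. In this section ``phrase'' refers to the search parse.

Let $P$ be a pattern of length $m$. As in \cite{KU96,KN11}, an occurrence is
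\emph{secondary} if it lies within one copy, and \emph{primary} otherwise.

\subsection{Primary Occurrences}

For $m=1$ the primary occurrences are literals, which we keep in a search tree
ordered by symbol. Let $m\ge2$. A primary occurrence has a phrase boundary
inside it. We call the offset $i$ of the first such boundary its \emph{cut}.

For each phrase boundary $p$ inside a document, we insert the reversed phrase
ending at $p$ in one compact trie, and the suffix of $T$ that follows $p$ in
another. The two lexicographic ranks of $p$ give a point of a grid. For each
$i\in[1,m-1]$, we search the first trie for the reverse of $P(0,i]$ and the
second for $P(i,m]$.

\paragraph{Finding the Two Parts.}
We use a weak prefix search \cite{BBPV10}. Each trie node stores its string
depth, its fingerprint, and the first symbols of its outgoing edges. To search
for a string $Q$, we follow a centroid decomposition of the trie.

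At the current centroid, test whether its depth is less than $|Q|$ and its
fingerprint is that of the corresponding prefix of $Q$. If not, continue in the
component above it. If so, take the child given by the next symbol of $Q$.
Return this child if its depth is at least $|Q|$, and otherwise continue in its
component. The search fails if the required child or component does not exist.

After $O(m)$ preprocessing of $P$, a search takes $O(\log^2N)$ time. If $Q$ is
a prefix of a stored string, only substrings of $T$ are compared, and the
search returns the locus of $Q$. In every case, the strings below a returned
node have length at least $|Q|$ and agree on their first $|Q|$ symbols.

\paragraph{Verifying the Cuts.}
The two nodes found for cut $i$ define a rectangle. If it has an active point,
we take one, $p_i$, and test whether $P$ occurs at $(p_i-i,\,p_i-i+m]$. If it
does, the active points of the rectangle are exactly the active boundaries with
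a primary occurrence of cut $i$, and we report them. If it does not, there are
no such boundaries.

Testing all the cuts in full could read $\Theta(m^2)$ symbols, so we test them
in stages. The \emph{blocks} of order $t$ are the nonempty intervals
$(a2^t,(a+1)2^t]\cap(0,m]$. Cut $i$ is inside one block of each order $t$ such
that $2^t\nmid i$. We compare these blocks of $P$ with the corresponding text
around $p_i$, by increasing order. We stop at the first mismatch, or once all
of $P$ has been matched. A test of order $t$ reads at most $2^t$ symbols.

\begin{lemma}\label{lem:verify}
The tests of all the cuts read $O(Hm\log m)$ symbols in total.
\end{lemma}
\begin{proof}
There are $O(m/2^t)$ cuts whose first test has order $t$, so the first tests
read $O(m\log m)$ symbols.

Fix a block of order $t$, with content $Y$. Each cut $i$ that passes its test
on this block exhibits an occurrence of $Y$ with the anchor $p_i$ inside it.
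The phrase that ends at $p_i$ has length at least $i$. Hence $p_i$ is the first
phrase boundary after $p_i-i$, and so $p_i-i$ determines $i$. Different cuts
thus exhibit different occurrences, and at most one exhibits the leftmost.

By Lemma~\ref{lem:offsets}(ii), the other cuts have their offsets in $C(Y)$. So
at most $4H+1$ cuts pass on this block. Their next tests read $O(H2^t)$
symbols. This sums to $O(Hm)$ for each of the $O(\log m)$ orders. \qed
\end{proof}

\subsection{Secondary Occurrences}

We keep the sources in a balanced \emph{source tree}, sorted by left end, whose
nodes store the maximum right end in their subtrees. It reports the sources
that cover a given interval in $O(\log N)$ time each, plus $O(\log N)$.

Whenever we find an occurrence, we \emph{propagate} it: each source that covers
it yields an occurrence in the corresponding copy, which we report and
propagate in turn. A secondary occurrence has a unique parent, which starts
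earlier. It is therefore reported exactly once.

\begin{theorem}\label{thm:build}
Given a non-overlapping parse of a collection with $s$ phrases, and any subset
$T$ of its documents, we can build an index of $T$ in $\Ot(s)$ time and
$O(s+z(T)+\plog N)$ words. With high probability, the index takes $O(z(T))$
words and finds the $\occ$ occurrences of every pattern of length $m$ in
$O((m+\occ)\log^3N)$ time.
\end{theorem}
\begin{proof}
Compute the two parses with Lemma~\ref{lem:parses}, and apply
Lemma~\ref{lem:seq}. Lemma~\ref{lem:sums} and its consequences supply the
sorted orders, the common prefix lengths of neighbors, the edge symbols and the
fingerprints. From these we assemble the tries and the grid. The search time
follows from Lemma~\ref{lem:verify}, with $O(\log N)$ time per symbol read, and
from the cost of the grid. \qed
\end{proof}

\section{Updates}

A \emph{rebuild} applies Theorem~\ref{thm:build} to the current collection.
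Let $T$ be the collection at the last rebuild, and $s\le2z(T)$ the size of its
extraction parse. Set $\beta=\max(1,\lfloor s/4\rfloor)$. The \emph{length} of
an update that inserts or deletes $D$ is $|D|+1$.

As long as the updates since the last rebuild have total length at most
$\beta$, we leave $T$ and its parses in place. Deleted documents of $T$ become
\emph{ghosts}, and inserted documents are \emph{pending}.

\paragraph{The Buffer.}
Ghosts and pending documents are stored explicitly, with distinct terminators.
Their suffixes are kept in lexicographic order in a balanced tree, which takes
$O(\beta)$ words. We insert the suffixes of a document from shortest to
longest. A comparison then needs only a first symbol and the rank of a suffix
already present, so each insertion takes $\Ot(1)$ time.

Each suffix has a \emph{reach}, and the tree stores subtree maxima. We can thus
list the suffixes that start with $P$ and have reach at least $m$ in
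$O(m\log N)$ time, plus $O(\log N)$ per suffix.

In a pending document the reach is infinite, and it is set to $0$ if the
document is deleted. At position $x$ of a ghost, the reach is the largest
$\ell$ such that $[x,x+\ell-1]$ is covered by the source of a copy that lies in
a surviving document. It is $0$ if there is no such copy.

\paragraph{Deleting a Document.}
To delete a document $D$ of $T$, we extract it and add it to the buffer. We
deactivate its grid points, remove its literals from their search tree, and
remove the sources of its copies from the source tree.

We then compute the reach of its positions. We also recompute the reach in
every ghost interval that was the source of a copy in $D$. No other reach
changes. Each value takes one prefix-maximum query in the source tree, and
there are at most $2|D|$ of them. The deletion takes $\Ot(|D|)$ time.

\paragraph{Searching between Rebuilds.}
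The tries and the grid give the primary occurrences in the surviving documents
of $T$. Lemma~\ref{lem:verify} still applies, since it concerns only the fixed
text $T$. We report and propagate these occurrences. From the buffer we obtain
the occurrences of reach at least $m$. Those in pending documents are reported.
Those in ghosts are propagated but not reported.

A surviving secondary occurrence has its parent either in a surviving document
or in a ghost. In the first case the parent is found by induction on position.
In the second it has reach at least $m$. So every occurrence is reported
exactly once. Each ghost occurrence that we visit has a surviving child, and
different ones have different children. The search time is therefore unchanged.

\paragraph{Rebuilding.}
When the total length exceeds $\beta$, we rebuild. The input is the extraction
parse of $T$, followed by the pending documents as literals, with all deleted
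documents marked dead. A deletion that triggers the rebuild only marks its
document.

An inserted document is read symbol by symbol. If the limit is exceeded in the
middle of it, we rebuild with the part read so far as a temporary last
document, and continue with the new limit. The next rebuild extends that
document with literals. An insertion that has caused a rebuild performs one
more when it ends, so no document is left partly pending.

\paragraph{Final Bounds.}
We can now state the main result.

\begin{theorem}\label{thm:main}
A collection of documents can be maintained with the following guarantees,
with high probability. Here $z$ is the LZ77 size of the current collection and,
during an update, the larger of its values before and after.
\begin{enumerate}
\item The structure takes $O(z+\plog N)$ words at all times, including the
working space of the updates.
\item Inserting or deleting a document $D$ takes amortized time $\Ot(|D|)$.
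\item The $\occ$ occurrences of a pattern of length $m$ are found in
$O((m+\occ)\log^3N)$ time, using $O(m+\occ)$ additional words. The first $\ell$
symbols of any document are extracted in $O(\ell\log N)$ time.
\item One operation can add documents described by $k$ literals and
non-overlapping copies of earlier text, and then delete any set of documents.
It takes $\Ot(z+k)$ time and $O(k)$ additional words.
\end{enumerate}
\end{theorem}
\begin{proof}
A parse of $T$ without its ghosts becomes a parse of $T$ if we add the ghosts
as literals. Appending documents cannot decrease the LZ77 size. Hence
$z\ge z(T)-\beta\ge z(T)/2-1$ between rebuilds, and the index and the buffer
take $O(z+\plog N)$ words.

A rebuild receives $O(\beta)$ phrases, so by Theorem~\ref{thm:build} it
respects the same bound. This includes the rebuilds in the middle of an
insertion, because truncating the last document does not increase the LZ77
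size.

A rebuild takes $\Ot(\beta)$ time. We charge it to the updates of total length
more than $\beta$ that triggered it. The extra rebuild at the end of an
insertion costs at most $\plog N$ times the preceding one, since a rebuild of
input size $s$ outputs $\Ot(s)$ phrases. We charge it to that one.

Part 3 was shown above. Part 4 is a single rebuild, with the $k$ phrases
appended to its input. Each rebuild draws fresh random bits after its text is
fixed, and a union bound over the rebuilds completes the proof. \qed
\end{proof}

\section{Conclusions}\label{sec:concl}

We have shown that a searchable collection can be kept within a constant factor
of its LZ77 size, up to a polylogarithmic additive term, while documents come
and go. No step ever holds a grammar or a block tree of the text in memory. The
batched primitives and the reparsing algorithm may be useful for other
computations on LZ77-compressed data.

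The remaining question of Kreft and Navarro, searching within a range of
documents, is unlikely to have a comparable answer. The following reduction
shows this even for static collections and ranges of one document.

\begin{proposition}
Suppose an index of $z\plog n$ words decides in $\plog n$ time whether a given
symbol occurs in a given document. Then any family of sets of total size $M$
can be stored in $M\plog M$ words, so that the disjointness of any two of them
is decided in $\plog M$ time.
\end{proposition}
\begin{proof}
Let the nonempty sets be $S_1,\dots,S_k$. For each element $e$, create a
document $E_e$ that lists the symbols $i$ with $e\in S_i$. Then, for each $j$,
create a document $A_j$ that concatenates the $E_e$ with $e\in S_j$. The
collection has $z=O(M)$ and $n=O(M^2)$. Symbol $i$ occurs in $A_j$ exactly when
$S_i\cap S_j\ne\emptyset$. \qed
\end{proof}

Such a structure for set disjointness is conjectured not to exist
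\cite{GKLP17}.

Several problems remain. We would like worst-case update times, a deterministic
algorithm, and a space bound in terms of the LZ77 variant that allows
overlapping sources. Fast edits at single arbitrary positions appear to require
random access in $O(z)$ words, which we do not provide.

\begin{thebibliography}{99}\small
\bibitem{BGI20} H. Bannai, T. Gagie, T. I. Refining the $r$-index.
\emph{Theor. Comput. Sci.} 812, 2020.
\bibitem{BBPV10} D. Belazzougui, P. Boldi, R. Pagh, S. Vigna. Fast prefix
search in little space, with applications. \emph{ESA}, 2010.
\bibitem{BEGGP20} P. Bille, M. B. Ettienne, T. Gagie, I. L. G{\o}rtz,
N. Prezza. Decompressing Lempel-Ziv compressed text. \emph{DCC}, 2020.
\bibitem{BEGV18} P. Bille, M. B. Ettienne, I. L. G{\o}rtz, H. W. Vildh{\o}j.
Time-space trade-offs for Lempel-Ziv compressed indexing.
\emph{Theor. Comput. Sci.} 713, 2018.
\bibitem{Sep26} P. Bille, I. L. G{\o}rtz, R. Jessen, J. Li, S. R. Tarnow,
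R. Zhou. Logarithmic separation between LZ77 and LZ-End and grammar
compression. arXiv:2610.32818, 2026.
\bibitem{BG26} I. Boneh, P. Gawrychowski. Random access to LZ-End: faster and
deterministic. arXiv:2607.14923, 2026.
\bibitem{CHLS07} H.-L. Chan, W.-K. Hon, T.-W. Lam, K. Sadakane. Compressed
indexes for dynamic text collections. \emph{ACM Trans. Algorithms} 3(2), 2007.
\bibitem{CEKNP21} A. R. Christiansen, M. B. Ettienne, T. Kociumaka, G. Navarro,
N. Prezza. Optimal-time dictionary-compressed indexes.
\emph{ACM Trans. Algorithms} 17(1), 2021.
\bibitem{DK26} A. Duyster, T. Kociumaka. Random access in grammar-compressed
strings: optimal trade-offs in almost all parameter regimes.
arXiv:2602.10864, 2026.
\bibitem{FT98} M. Farach, M. Thorup. String matching in Lempel-Ziv compressed
strings. \emph{Algorithmica} 20(4), 1998.
\bibitem{FGGK15} J. Fischer, T. Gagie, P. Gawrychowski, T. Kociumaka.
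Approximating LZ77 via small-space multiple-pattern matching. \emph{ESA}, 2015.
\bibitem{GGJN24} T. Gagie, A. Goga, A. Je\.z, G. Navarro. Space-efficient
conversions from SLPs. arXiv:2212.02327.
\bibitem{GNP20} T. Gagie, G. Navarro, N. Prezza. Fully functional suffix trees
and optimal text searching in BWT-runs bounded space. \emph{J. ACM} 67(1),
2020.
\bibitem{GKLP17} I. Goldstein, T. Kopelowitz, M. Lewenstein, E. Porat.
Conditional lower bounds for space/time tradeoffs. \emph{WADS}, 2017.
\bibitem{GGV03} R. Grossi, A. Gupta, J. S. Vitter. High-order
entropy-compressed text indexes. \emph{SODA}, 2003.
\bibitem{Jez15} A. Je\.z. Approximation of grammar-based compression via
recompression. \emph{Theor. Comput. Sci.} 592, 2015.
\bibitem{KU96} J. K\"arkk\"ainen, E. Ukkonen. Lempel-Ziv parsing and
sublinear-size index structures for string matching. \emph{WSP}, 1996.
\bibitem{KR87} R. M. Karp, M. O. Rabin. Efficient randomized pattern-matching
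algorithms. \emph{IBM J. Res. Dev.} 31(2), 1987.
\bibitem{KK23} D. Kempa, T. Kociumaka. Collapsing the hierarchy of compressed
data structures: suffix arrays in optimal compressed space. \emph{FOCS}, 2023.
\bibitem{KS22} D. Kempa, B. Saha. An upper bound and linear-space queries on
the LZ-End parsing. \emph{SODA}, 2022.
\bibitem{KNO24} T. Kociumaka, G. Navarro, F. Olivares. Near-optimal search time
in $\delta$-optimal space, and vice versa. \emph{Algorithmica} 86, 2024.
\bibitem{Kos26} D. Kosolobov. Compressed index with construction in compressed
space. arXiv:2602.13735, 2026.
\bibitem{KN11} S. Kreft, G. Navarro. Self-indexing based on LZ77. \emph{CPM},
2011. arXiv:1101.4065.
\bibitem{MNV15} J. I. Munro, Y. Nekrich, J. S. Vitter. Dynamic data structures
for document collections and graphs. \emph{PODS}, 2015.
\bibitem{Nav21} G. Navarro. Indexing highly repetitive string collections,
parts I and II. \emph{ACM Comput. Surv.} 54(2), 2021.
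\bibitem{NIIBT20} T. Nishimoto, T. I, S. Inenaga, H. Bannai, M. Takeda. Dynamic
index and LZ factorization in compressed space. \emph{Discrete Appl. Math.}
274, 2020.
\bibitem{ZL77} J. Ziv, A. Lempel. A universal algorithm for sequential data
compression. \emph{IEEE Trans. Inf. Theory} 23(3), 1977.
\end{thebibliography}
\end{document}
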